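\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cov}{\mathrm{Cov}}

\renewenvironment{proof}[1][Proof]{\begin{trivlist} \item[\hskip \labelsep {\bfseries #1:}]}{\qed\end{trivlist}}

\begin{document}

\title{Unipotent Connections on Planar Graphs and\\ Sharp Decay of Correlations in the Abelian Sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the planar abelian sandpile decorrelates. Every local function of the heights has a dipole moment, which governs a finite-size correction of order $R^{-1}$ and correlations of order $r^{-2}$. Both orders are attained on $\Z^2$ by an event on two adjacent sites. On the Archimedean lattice $(3,12^2)$ they are attained by the height itself, so the exponent of the height--height correlation is not universal. The main tool is a non-split limit of direct sums of flat line bundles.
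\end{abstract}

\maketitle

\section{Introduction}

This paper relates the stationary measure $\nu$ of the abelian sandpile on a periodic planar graph to flat rank two connections on that graph. The probability of a local event under $\nu$ depends on how far-reaching branches of a spanning tree are connected, and the ordinary Laplacian sees only part of this information. We show that a connection whose holonomy is a Jordan block sees all of it. This gives the leading asymptotics of every local observable. The decay turns out to be slower than in the sandpile correlations computed so far.

\subsection{Sandpiles and Logarithmic Field Theory}

Majumdar and Dhar \cite{MD1} showed that on $\Z^2$ the correlation of two minimal heights at distance $r$ decays like $r^{-4}$. Their method covers the so-called minimal subconfigurations, with the same exponent \cite{MR, JW}. Larger heights are much harder \cite{Pr}. At distance $R$ from a straight boundary their probabilities have corrections of order $R^{-2}\log R$ \cite{JPR}, and their correlations with a minimal height are of order $r^{-4}\log r$ \cite{PGPR, PR1}. In the language of logarithmic conformal field theory, all these observables have scaling dimension two.

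To our knowledge, two basic questions have remained open. The first asks for the true exponents for a \emph{general} local event. Athreya and J\'arai \cite{AJ} proved that the finite-volume measures converge. Gamlin and J\'arai \cite{GJ} bounded the error by a negative power of $R$, with a small exponent in the plane. The second question is whether the dimension of the height variable is the same on every planar lattice, as universality would suggest. The calculations on the honeycomb and triangular lattices \cite{ADMR, PR2} support this. For recent work on universality see \cite{EJ, LHB}.

\subsection{Summary of the method}

We borrow the main idea from Creutzig, Milas and Rupert \cite{CMR}, who credit related constructions to Murakami and Nagatomo. They choose a basis of a direct sum of two generic quantum group modules that degenerates at a special parameter, so that the limit is indecomposable. Invariants pass to the limit, and derivatives of the generic invariants appear as nilpotent parts. We do the same with two flat line bundles of opposite holonomy around a hole in the graph. The split limit identifies different connection patterns of spanning forests. The non-split limit keeps them linearly independent (Theorem \ref{thm:separate}). Every local function of the sandpile is therefore represented by a polynomial in free fermions.

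For one hole, the closest earlier work is that of Kenyon and Wilson \cite{KW}. They obtain connection probabilities from a line bundle by letting the holonomy tend to one in formulas with poles. Panova and Wilson \cite{PW} wrote the results as Pfaffians, and Wilson \cite{W2} announced an application to local statistics of the sandpile. Our Proposition \ref{prop:onepoint} is an operator form of these results. Rank two connections on forests are due to Kenyon \cite{Ke}, unipotent holonomy was used for double dimers by Dub\'edat \cite{Du}, and Grassmann expansions over forests appear in \cite{CJS}. The advantage of operators is that they can be multiplied. For two holes the product no longer gives the exact probability, but we show that it fails only on forests of negligible total weight.

\subsection{Results}

Let $\G$ be a connected planar graph, periodic under a lattice $L$ of translations. We use the isotropic coordinates and the constant $\kappa>0$ of Section \ref{sec:potential}. For $\Z^2$ these are the usual coordinates, and $\kappa=1/2\pi$. Fix a vertex $x$. For a finite set $\Lambda\ni x$, let $\nu_\Lambda$ be the sandpile measure on $\Lambda$ and let $R$ be the distance from $x$ to $\Lambda^c$. Let $Z$ be the displacement of simple random walk from $x$ at its exit from $\Lambda$. A function of the heights is \emph{local} if it depends on finitely many of them. We write $f_z$ for the translate of $f$ by $z\in L$.

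\begin{theorem}\label{thm:main}
There are $\delta>0$ and a linear map $f\mapsto\mu_f\in\R^2$ on local functions with the following properties.
\begin{enumerate}
\item If $\Lambda^c$ is connected, then
\[
\nu_\Lambda(f)=\nu(f)-\kappa\,\mu_f\cdot\E\left[\frac{Z}{|Z|^2}\right]+O\left(\frac{\log R}{R^{2}}\right).
\]
\item For local functions $f,f'$ and $z\in L$,
\[
\Cov_\nu(f,f'_z)=\kappa^2\,\frac{(\mu_f\cdot z)(\mu_{f'}\cdot z)}{|z|^4}+O\left(|z|^{-2-\delta}\right).
\]
\end{enumerate}
The implied constants depend only on $\G$, $x$, $f$ and $f'$.
\end{theorem}

We call $\mu_f$ the \emph{dipole moment} of $f$. It vanishes when $f$ has a rotational symmetry, which is why it is absent from the known single-site formulas. In general it does not vanish, and this answers the first question.

\begin{theorem}\label{thm:square}
On $\Z^2$, all local functions satisfy $\nu_\Lambda(f)-\nu(f)=O(R^{-1})$ for arbitrary finite $\Lambda$, and $\Cov_\nu(f,f'_z)=O(|z|^{-2})$. Neither bound can be improved. Indeed, the indicator $f$ of the event $\{h(0,0)=1,\ h(1,0)=3\}$ has
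\[
\mu_f=-\frac{(\pi-2)(5-\pi)(3\pi-8)}{8\pi^3}\,(1,0).
\]
\end{theorem}

The second question has a negative answer, already among vertex-transitive lattices. Recall that in the Archimedean lattice $(3,12^2)$ every vertex lies on one triangle and two dodecagons.

\begin{theorem}\label{thm:universal}
On the square, triangular, honeycomb and kagome lattices,
\[
\Cov_\nu(h(x),h(x+z))=O(|z|^{-2-\delta}).
\]
On the lattice $(3,12^2)$ there is a vector $\mu\neq0$ such that
\[
\Cov_\nu(h(x),h(x+z))=\kappa^2\,\frac{(\mu\cdot z)^2}{|z|^4}+O(|z|^{-2-\delta}).
\]
\end{theorem}

Fields of dimension one do occur in the conformal description proposed in \cite{JPR}, and the orientations of edges of the spanning tree have this dimension; see \cite{Ru}. Our results show that such a field is visible in the heights themselves. As a consequence, counts of local patterns have anomalously large fluctuations (Corollary \ref{cor:variance}).

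\subsection{Future work}

When a dipole moment vanishes, Theorem \ref{thm:main}(2) is only an upper bound. In particular we do not treat the order $r^{-4}\log^2r$ predicted in \cite{JPR} for single heights on $\Z^2$. Correlations of three or more general local functions would need cancellations among the exceptional forests, which we only count. Our method uses planarity and says nothing about higher dimensions.

\section{The abelian sandpile on a periodic planar graph}

\subsection{Potential theory}\label{sec:potential}

We assume that $\G$ is drawn with polygonal edges and that $L$ has finitely many orbits of vertices and edges. Let $\Delta u(v)=\sum_{w\sim v}(u(v)-u(w))$. Up to a constant, there is a unique harmonic map $p$ from the vertices to $\R^2$ with $p(v+z)=p(v)+z$ for $z\in L$. For an ordered pair of vertices $e=(v,w)$ we write $d_eu=u(w)-u(v)$. After a linear change of coordinates,
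\[
\sum_{e\in E(\G)/L}(\theta\cdot d_ep)^2=\frac{\mathrm{area}(\R^2/L)}{2\pi\kappa}\,|\theta|^2\qquad(\theta\in\R^2),
\]
and this defines $\kappa$.

The operator $\Delta$ has a symmetric fundamental solution with
\[
G(v,w)=-\kappa\log|p(v)-p(w)|+\mathrm{const}+O(|v-w|^{-2}).
\]
See \cite{LL} for $\Z^2$ and \cite{KU} for periodic graphs. There is no term of order $|v-w|^{-1}$ for the following reason. In the Fourier transform with phases $e^{i\theta\cdot p}$, the lowest eigenvalue of $\Delta$ is even in $\theta$. Since $p$ is harmonic, its eigenvector is constant up to $O(|\theta|^2)$.

For a pair $e$ of vertices near $x$, the \emph{dipole potential} $g_e(v)=d_eG(\cdot,v)$ therefore satisfies
\begin{equation}\label{eq:dipole}
g_e(v)=\kappa\,\frac{d_ep\cdot(v-x)}{|v-x|^2}+O(|v-x|^{-2}).
\end{equation}
Its differences along edges are $O(|v-x|^{-2})$. If $u$ is harmonic in the disc of radius $\rho$ about an edge $e$, then
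\begin{equation}\label{eq:gradient}
|d_eu|\leq C\rho^{-1}\max|u|.
\end{equation}
Indeed, for a smooth cutoff $\chi$ of $p$ at scale $\rho$ we have $d_eu=\sum u\,(\chi\Delta g_e-\Delta(\chi g_e))$, and the bracket is $O(\rho^{-3})$. All of this also applies to the dual graph. Throughout, $c$ and $C$ denote positive constants.

\subsection{Groves}

Given $\Lambda$, merge $\Lambda^c$ into one vertex $s$, the sink. A configuration assigns a height $h(v)\in\{1,\dots,\deg v\}$ to each $v\in\Lambda$. Declare $s$ burnt, and repeatedly burn any vertex whose height exceeds the number of its edges to unburnt vertices. The configuration is \emph{recurrent} if every vertex burns. The measure $\nu_\Lambda$ is uniform on recurrent configurations. On any finite graph with a sink, their number equals the number $\tau$ of spanning trees \cite{Dh, MD2}.

Let $Q\subset\Lambda$. The edges $e_1,\dots,e_n$ leaving $Q$ are called \emph{nodes}, and we regard node $i$ as located at the outer endpoint $x_i$ of $e_i$. A \emph{grove} is a spanning forest of the graph with $Q$ deleted in which every tree contains $s$ or a node. The tree of $s$ is the \emph{root tree}, and the other trees are \emph{floating}. A grove induces a partition $\pi$ of the nodes with a marked, possibly empty, root block.

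Let $\G_\pi$ be the graph formed by $Q$ and one further vertex for each block, where $e_i$ ends at the block of $i$. Its sink is the root block. For a function $f$ of the heights on $Q$, let $w_f(\pi)$ be the sum of $f$ over the recurrent configurations of $\G_\pi$. This is zero if $\G_\pi$ is disconnected. The next lemma uses burning in stages, as in \cite{Pr, JW}; compare \cite{W2}.

\begin{lemma}\label{lem:groves}
We have $\tau\,\nu_\Lambda(f)=\sum_{\mathrm{groves}}w_f(\pi)$.
\end{lemma}

\begin{proof}
We may assume that $f$ is the indicator of one assignment of heights on $Q$. Fix an ordering of $Q$. Burn outside $Q$ for as long as possible, then burn the first burnable vertex of $Q$, and repeat. A recurrent configuration produces an enumeration $v_1,\dots,v_m$ of $Q$ and a partition $A_0,\dots,A_m$ of $\Lambda\setminus Q$. Here $A_k$ burns right after $v_k$, and $v_0=s$. Whether these data are compatible with the heights on $Q$ depends only on the enumeration and on which $A_k$ contains each node.

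Fix compatible data. From the height of each vertex in $A_k$ subtract the number of its edges to vertices of later stages. The remaining condition is that the result is recurrent on the graph induced on $A_k\cup\{v_k\}$, with sink $v_k$. So the configurations with these data are equinumerous with the forests whose trees span the sets $A_k\cup\{v_k\}$.

Such a forest is a grove together with a choice of one node in each floating tree. Hence $\tau\nu_\Lambda(f)=\sum_{\mathrm{groves}}w(\pi)$ for a function $w$ that does not depend on the graph outside $Q$. The same argument applies to $\G_\pi$, which has exactly one grove. This gives $w=w_f$.
\end{proof}

\section{Local observables via a deformable connection}

From now on a \emph{hole} is a finite connected set $Q$ whose complement is connected. Every local function is supported in a hole containing $x$. The duals of $e_1,\dots,e_n$ form a simple cycle, which we number counterclockwise. Let $F_i$ be the face between $e_i$ and $e_{i+1}$.

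We choose the numbering so that some dual path leads from $F_n$ to infinity without meeting the other $F_i$. A \emph{zipper} is a simple path of this kind that follows a ray, with bounded deviation and bounded backtracking. Let $\omega_{uv}\in\{0,\pm1\}$ be the signed crossing number of the edge $uv$ with the zipper. The sum of $\omega$ along a closed path is its winding number about $F_n$.

\subsection{The deformable family}

Let $\mathcal L_t$ be the flat line bundle with transport $e^{t\omega_{uv}}$. For $\epsilon\neq0$ let $\mathcal X_t$ be the rank two bundle with transport
\[
\exp\left(\omega_{uv}\begin{pmatrix}t&\epsilon\\0&-t\end{pmatrix}\right).
\]
For $t\neq0$ we have $\mathcal X_t\cong\mathcal L_t\oplus\mathcal L_{-t}$, through a change of basis with a pole at $t=0$. The fibre $\mathcal X_0$ is a non-split self-extension of the trivial bundle. It plays the role of the projective module in \cite{CMR}, and we work directly with it.

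Attach Grassmann variables $\phi_v,\psi_v$ to the vertices, with $\phi_s=\psi_s=0$ and $\int\prod_v\phi_v\psi_v=1$. The covariant differences of $\mathcal X_0$ give the edge $e=uv$ the weight
\begin{equation}\label{eq:weight}
1+(\phi_v-\phi_u-\epsilon\omega_{uv}\psi_u)(\psi_v-\psi_u)=\exp\left(d_e\phi\,d_e\psi+\epsilon\omega_{uv}\psi_v\psi_u\right).
\end{equation}

Write $\phi_i,\psi_i$ for the variables at $x_i$, and let $O$ be an even polynomial in them. We define the \emph{value} of $O$ on a grove as follows. Set the variables on the root tree to zero. On each floating tree $C$ choose a primitive $\vartheta$ of $\omega$, and substitute
\begin{equation}\label{eq:subst}
\phi_i=\phi_C+\epsilon\vartheta_i\psi_C,\qquad\psi_i=\psi_C.
\end{equation}
Then integrate over all $\phi_C,\psi_C$. The result does not depend on the additive constants in $\vartheta$.

\begin{lemma}\label{lem:forest}
The integral of $O$ against the weights \eqref{eq:weight}, over the graph with $Q$ deleted, is the sum of the values of $O$ on all groves.
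\end{lemma}

\begin{proof}
Expand the product over sets of edges. The differences of $\psi$ around a cycle are linearly dependent, so only forests contribute. The product over the edges of a tree is the Grassmann delta function imposing \eqref{eq:subst}, or imposing zero on the root tree. If a tree contains neither $s$ nor a node, the integrand does not depend on its variables and the integral vanishes.
\end{proof}

\subsection{Separation of patterns}

A \emph{pattern} is a noncrossing partition of $\{1,\dots,n\}$ with a marked nonempty root block $B$. We define the value of $O$ on a pattern by \eqref{eq:subst}, with $\vartheta_i=1$ for $i<\min B$ and $\vartheta_i=0$ otherwise.

Two nodes $i<j$ on a floating tree determine a Jordan curve, formed by their path in the tree, the edges $e_i,e_j$, and a path in $Q$. We call it a \emph{loop} of that tree at $Q$. Consider a nonempty family of trees containing nodes, which includes the root tree if that contains a node. We call the family \emph{exposed} if no loop of another floating tree surrounds any of its members.

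\begin{lemma}\label{lem:exposed}
Merging an exposed family into one root block gives a pattern. On the other floating trees, the primitives of $\omega$ agree with the $\vartheta_i$ of this pattern up to constants.
\end{lemma}

\begin{proof}
The loop of $i<j$ separates the nodes between $i$ and $j$ from the remaining nodes and $F_n$. The merged block $B$ lies outside the loop. If $B$ lies between $i$ and $j$, the loop surrounds $F_n$ clockwise, and $\vartheta_j-\vartheta_i=-1$. Otherwise no element of $B$ lies between them, $F_n$ is outside the loop, and $\vartheta_j=\vartheta_i$.
\end{proof}

The \emph{charge} of a monomial is its degree in $\phi$ minus its degree in $\psi$.

\begin{theorem}\label{thm:separate}
Every function on patterns is the value of a finite sum $O=\sum_{k\geq0}\epsilon^{-k}O_k$. Here $O_k$ is a polynomial of charge $2k$ in the $\phi_i-\phi_j$ and the $\psi_i$, and does not depend on $\epsilon$.
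\end{theorem}

\begin{proof}
For a set $D$ of nodes, let $a_D\in\R^n/\R(1,\dots,1)$ and $b_D\in\R^n$ be its indicator vectors. The value on a pattern $\pi$ is the pairing with
\[
\Omega_\pi=\bigwedge_{C\neq B}a_C\wedge(b_C+\epsilon\,a_{C^-}),\qquad C^-=\{i\in C: i<\min B\}.
\]
Put $C^+=C\setminus C^-$. Call a block $C\neq B$ \emph{wrapping} if both $C^\pm$ are nonempty, and \emph{ordinary} otherwise. The wrapping blocks $C_1,\dots,C_k$ are nested around $B$. Splitting each of them into its two halves gives a noncrossing partition $\pi'$. Its \emph{special} blocks
\[
C_1^-,\dots,C_k^-,\ B,\ C_k^+,\dots,C_1^+
\]
occur in this order, and none of them is nested in another block of $\pi'$.

The part of $\Omega_\pi$ of highest charge is
\[
\pm\epsilon^k\bigwedge_{D\in\pi',\,D\neq B}a_D\ \wedge\bigwedge_{C\text{ ordinary}}b_C.
\]
Since $\sum_Da_D=0$, we may omit the block containing $n$ instead of $B$. Use the bases $u_i=a_{\{1,\dots,i\}}$ for $i<n$, and $b_i=b_{\{i\}}$. If $n\notin D$, then $a_D$ is $u_{\max D}$ plus terms of smaller index. Likewise $b_C$ is $b_{\min C}$ plus terms of larger index.

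Order monomials first by charge, then by the sum of their $u$-indices, and then by minus the sum of their $b$-indices. Then $\Omega_\pi$ has a unique largest monomial, with coefficient $\pm\epsilon^k$. This monomial records the maxima of all blocks of $\pi'$ and the minima of the ordinary blocks.

These data determine $\pi$. Read $1,\dots,n$ while keeping a stack of open blocks. A recorded minimum opens an ordinary block. Any other index joins the top block of the stack, or opens a special block if the stack is empty. A maximum closes the top block. This recovers $\pi'$ with its special blocks. The middle special block is $B$, and the others pair off symmetrically.

The matrix of coefficients of these leading monomials in the $\Omega_\pi$ is therefore triangular and invertible. A monomial of charge $2k$ always has a coefficient in $\epsilon^k\Z$. So a linear combination of the dual monomials, each multiplied by its $\epsilon^{-k}$, takes any prescribed values.
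\end{proof}

\begin{remark}
The split limit $\epsilon=0$ does not separate patterns. For $n=3$ it makes the sum of the three $\Omega_\pi$ with $|B|=2$ equal to the sum of the three with $|B|=1$ and one other block. The height at a vertex of degree three distinguishes exactly these two classes.
\end{remark}

\subsection{Dipole moments}\label{sec:moment}

Let $\langle\,\cdot\,\rangle_\Lambda$ be the normalized Gaussian integral with weight $\exp\sum_ed_e\phi\,d_e\psi$ on the whole of $\Lambda$. Then $\langle d_e\phi\,\psi_v\rangle_\Lambda=g^\Lambda_e(v)$ is the dipole potential that vanishes outside $\Lambda$. Let $T_Q$ consist of a spanning tree of $Q$ and the edge $e_1$. Put
\[
K_Q=\prod_{e\in T_Q}d_e\phi\,d_e\psi\prod_{e\text{ meeting }Q}(1-d_e\phi\,d_e\psi),\qquad J=\sum_{uv}\omega_{uv}\psi_v\psi_u.
\]
Inserting $K_Q$ and integrating over the variables in $Q$ deletes $Q$ from the graph. Given $f$, choose $O$ for the function $w_f$ by Theorem \ref{thm:separate}, and define
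\[
\OO_f=K_Q\sum_kO_k\,\frac{J^k}{k!}.
\]
This is the constant term in $\epsilon$ of $K_QOe^{\epsilon J}$. In finite volume we stop the zipper at the first face with a vertex outside $\Lambda$.

\begin{proposition}\label{prop:onepoint}
If $\Lambda^c$ is connected and $R$ is large, then $\nu_\Lambda(f)=\langle\OO_f\rangle_\Lambda$.
\end{proposition}

\begin{proof}
No loop of a floating tree surrounds a vertex of the root tree or the end of the zipper. If the root block is nonempty, the value of $O$ on the grove is therefore $w_f(\pi)$ by Lemma \ref{lem:exposed}. If it is empty, then $w_f(\pi)=0$. The value also vanishes in that case, because the integrand is invariant under a common shift of all $\phi_C$. Now apply Lemmas \ref{lem:groves} and \ref{lem:forest}.
\end{proof}

For functions $a,b$ on the vertices put
\[
J(a,b)=\sum_{uv}\omega_{uv}\bigl(a(v)b(u)-a(u)b(v)\bigr).
\]
By Wick's theorem, $\langle\OO_f\rangle_\Lambda=\Phi_f[g^\Lambda]$. Here $\Phi_f[g]$ is a fixed polynomial in finitely many numbers $g_e(v)$ and $J(g_e,g_{e'})$, with $e,e',v$ near $x$.

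For an infinite zipper, the sums $J(g_e,g_{e'})$ and $J(g_e,1)$ converge by \eqref{eq:dipole}. They do not depend on the direction of the zipper. Indeed, each is the flux of a flow that is $O(|v|^{-2})$ and has no divergence away from $Q$ and the $x_i$. Let $q_e$ be the derivative of $\Phi_f[g]$ with respect to adding a constant to $g_e$. We define
\begin{equation}\label{eq:mu}
\mu_f=\sum_eq_e\,d_ep.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The function $u_e=g_e^\Lambda-g_e$ is harmonic in $\Lambda$ and equals $-g_e$ outside. By \eqref{eq:dipole}, we have $|u_e|\leq C/R$ and
\begin{equation}\label{eq:exit}
u_e(x)=-\kappa\,d_ep\cdot\E\left[Z/|Z|^2\right]+O(R^{-2}).
\end{equation}
Direct the zipper to a nearest vertex of $\Lambda^c$. At distance $k\leq R$ from $x$, the bound \eqref{eq:gradient} shows that $|u_e-u_e(x)|\leq Ck/R^2$. It also shows that the differences of $u_e$ there are at most $C/(R(R-k+1))$.

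We compare $J(g_e^\Lambda,g_{e'}^\Lambda)$ on the stopped zipper with $J(g_e+u_e(x),g_{e'}+u_{e'}(x))$ on the infinite one. Their difference is at most a constant times
\[
\frac1{R^2}+\sum_{1\leq k\leq R}\left(\frac1{k^2}\cdot\frac{k}{R^2}+\frac1k\cdot\frac1{R(R-k+1)}\right)=O\left(\frac{\log R}{R^2}\right).
\]
For $v$ near $x$ we also have $g_e^\Lambda(v)=g_e(v)+u_e(x)+O(R^{-2})$. Hence
\[
\langle\OO_f\rangle_\Lambda=\Phi_f[g]+\sum_eq_eu_e(x)+O(R^{-2}\log R).
\]
Letting $R\to\infty$ identifies $\Phi_f[g]$ with $\nu(f)$. The formula now follows from \eqref{eq:exit}.

Finally, let $\theta$ be a unit vector, and let $\Lambda$ approximate the disc of radius $2R$ about $x-R\theta$. The invariance principle and the Poisson formula give
\begin{equation}\label{eq:disc}
\E\left[Z/|Z|^2\right]=\frac{\theta+o(1)}{3R}.
\end{equation}
So the formula determines $\mu_f$. In particular $\mu_f$ is linear in $f$, invariant under translations, and independent of our choices.
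\end{proof}

\begin{corollary}\label{cor:rotation}
If $f$ is invariant under a nontrivial rotation preserving $\G$, then $\mu_f=0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}(1) and \eqref{eq:disc}, the rotation fixes $\mu_f$.
\end{proof}

\section{Correlations and dipole moments}

Let $y=x+z$ with $r=|z|$ large. Let $Q$ and $Q'$ be holes for $f$ and $f'_z$, with operators $O$ and $O'$. Take their zippers along the line through $x$ and $y$, pointing away from each other. We use the connection $\epsilon\omega+\epsilon'\omega'$ with independent parameters $\epsilon,\epsilon'$. Let $\Lambda$ approximate a disc about $x$ of radius much larger than $r$.

Groves now refer to $Q\cup Q'$. By Lemma \ref{lem:forest}, $\tau\langle\OO_f\OO_{f'_z}\rangle_\Lambda$ is the sum over groves of the constant term, in $\epsilon$ and $\epsilon'$, of the value of $OO'$. We compare this constant term with $w_{ff'_z}(\pi)$.

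\subsection{Regular groves}

A \emph{bridge} is a floating tree containing nodes of both holes. A grove is \emph{exceptional} if it has at least two bridges and a nonempty root block. Otherwise it is \emph{regular}.

\begin{proposition}\label{prop:regular}
On a regular grove, the constant term of the value of $OO'$ is $w_{ff'_z}(\pi)$.
\end{proposition}

\begin{proof}
If the root block is empty, both numbers vanish as before. By symmetry, assume that the root tree contains a node of $Q$.

Suppose that there is one bridge $C$. Let $\beta$ be $w_f$ of the partition induced at $Q$. Let $\alpha$ be $w_f$ of that partition with $C$ merged into the root block. Define $\alpha',\beta'$ at $Q'$ in the same way. If the root tree has no node of $Q'$, then $\beta'=0$.

The vertices $s$ and $C$ separate $\G_\pi$ into two sides. A configuration on $\G_\pi$ is recurrent exactly when two conditions hold. It must be recurrent with $\{s,C\}$ as the sink, and $C$ must be burnable once the fire from $s$ has spread as far as it can without $C$. The number of heights at $C$ satisfying the second condition is the number of edges from $C$ to burnt vertices. This is a sum of contributions from the two sides. Therefore
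\[
w_{ff'_z}(\pi)=\beta\alpha'+\alpha\beta'.
\]

We turn to the operators. No loop at $Q'$ surrounds $Q$, since $Q$ is adjacent to the root tree. So the primitive of $\omega$ is constant on the $Q'$-nodes of each floating tree, and can be absorbed into $\phi$. The bridge is adjacent to $Q$, so no loop of another tree at $Q'$ surrounds it.

Integrate $O'$ over the floating trees at $Q'$ other than $C$. The result is even in $\phi_C,\psi_C$, and by Lemma \ref{lem:exposed} it equals $\alpha'+\beta'\phi_C\psi_C$. When the root tree has no node of $Q'$, the second coefficient vanishes by shift invariance, as it should.

No pole in $\epsilon'$ is left, so we may set $\epsilon'=0$ in the substitution for $O$. Integrating $O$ in the same way gives $\tilde\alpha+\beta\phi_C\psi_C$, because the root tree is exposed. If the root tree has a node of $Q'$, the argument above gives $\tilde\alpha=\alpha$. Otherwise $\beta'=0$ and $\tilde\alpha$ plays no role. The last integration yields $\beta\alpha'+\alpha\beta'$.

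If there is no bridge, the same reasoning shows that both numbers equal $\beta\beta'$.
\end{proof}

\subsection{Exceptional groves}

We use Wilson's algorithm \cite{W1}, planar duality, and two further standard facts about the uniform spanning tree $T$.

The first is monotonicity \cite{BLPS}. Condition on $T$ outside a finite connected subgraph. An increasing event inside it is then at most as likely as for the free uniform spanning tree of the subgraph. A decreasing event is at most as likely as for the wired one.

The second is Fomin's identity \cite{Fo}. Take three vertices on a common face of a rooted plane graph. Let $H_i(b)$ be the probability that random walk from the $i$-th vertex reaches the root through the edge $b$. Then the three branches to the root are disjoint with probability
\begin{equation}\label{eq:fomin}
\sum_{\{b_1,b_2,b_3\}}\bigl|\det(H_i(b_j))\bigr|\leq\|H_2-H_1\|_1\,\|H_3-H_1\|_1.
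\end{equation}
There is no cancellation in the determinants, since planarity allows only three matchings and these differ by even permutations.

\begin{lemma}\label{lem:count}
The number of exceptional groves is at most $C\tau r^{-2-c}$.
\end{lemma}

\begin{proof}
By symmetry, assume that the root tree contains a node of $Q$. Add fixed spanning trees of $Q$ and $Q'$. Join $Q$ by one edge to each tree containing one of its nodes. Then complete to a spanning tree $T$ with edges leaving $Q'$. The grove can be read off from $T$.

Choose disjoint simply connected neighbourhoods $U$ of $Q$ and $U'$ of $Q'$, of radius about $r/3$. The root tree and two bridges give three disjoint paths in $T$ from the spanning tree of $Q$ to $\partial U$. This is an increasing event in $U$. The two bridges also contain two nodes of $Q'$ that are not connected within $U'$. This is a decreasing event in $U'$. By monotonicity we may bound the first event in the free tree, bound the second in the wired tree, and multiply.

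For the second event, random walk from one node must reach $\partial U'$ without meeting the branch of the other. In each dyadic annulus it makes a circuit with probability at least $c$. So the event has probability at most $Cr^{-c}$.

For the first event, contract $Q$ and pass to the dual tree, rooted at the outer face. The three paths cut $U$ into three sectors. Hence three of the faces $F_i$ have disjoint dual branches, and they lie on a common dual face. By \eqref{eq:fomin}, it suffices to show that $|u(F_i)-u(F_j)|\leq C/r$ for every harmonic $u$ on this dual graph with boundary values bounded by one.

Let $u_0$ be the harmonic function with the same boundary values on the dual of $U$ itself. By \eqref{eq:gradient}, its differences near $Q$ are $O(1/r)$. On the dual of the contracted graph, $\Delta(u-u_0)$ is supported on the $F_i$, has sum zero, and is $O(1/r)$. The Dirichlet energy $\mathcal E$ of $u-u_0$ thus satisfies $\mathcal E\leq Cr^{-1}\mathcal E^{1/2}$. This proves the required bound, and the first event has probability at most $Cr^{-2}$.
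\end{proof}

\begin{proposition}\label{prop:error}
For some $\delta>0$, uniformly in the size of $\Lambda$,
\[
\nu_\Lambda(ff'_z)=\langle\OO_f\OO_{f'_z}\rangle_\Lambda+O(r^{-2-\delta}).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:groves} and Proposition \ref{prop:regular}, only exceptional groves contribute to the difference. Each contributes at most $C(1+W)^m/\tau$, for a fixed $m$. Here $W$ is the largest absolute winding about either hole of a path joining two nodes in a floating tree. These are paths of the tree $T$ constructed in Lemma \ref{lem:count}. By that lemma and H\"older's inequality, it is enough to bound $W$ by a function of the uniform spanning tree whose moments grow at most like powers of $\log r$.

Fix a point $o$ in the first face of one of the zippers. A \emph{jump} is a piece of a path that starts at a vertex $w$ with $|w-o|\leq3r$ and ends at distance at least $c(1+|w-o|)$ from $w$. Consider a simple path between two nodes that winds $N$ times about $o$. Each of its excursions outside the disc of radius $2r$ about $o$ is a simple arc with both ends on the circle, so it winds less than once. The continuous argument of the path therefore takes a value in every interval of length $2\pi$ between its end values at some time when the path is in the disc. It follows that the path contains at least $cN-C$ disjoint jumps.

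The path in $T$ from a node $u$ to a node $v$ is the loop erasure of random walk on $\Lambda\cup\{s\}$, started at $u$ and stopped at $v$. Disjoint jumps of the loop erasure give disjoint jumps of the walk. Divide the walk into rounds. A round starts at a vertex $w$ with $|w-o|\leq4r$ and lasts until the walk has moved by $c'(1+|w-o|)$. The next round starts as soon as the walk is again within $4r$ of $o$. For small $c'$, every jump contains the end of a round.

Since $p$ is harmonic, a round started at $w$ has expected duration at least $c(1+|w-o|)^2$. The expected number of visits to $w$ before hitting $v$ is at most $\deg w$ times the effective resistance between $w$ and $v$, which is $O(\log r)$. From any starting point, the expected number of rounds is therefore at most
\[
C\log r\sum_{|w-o|\leq5r}(1+|w-o|)^{-2}\leq C\log^2r.
\]
By the strong Markov property, its $k$-th moment is at most $k!\,(C\log^2r)^k$.
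\end{proof}

\subsection{The leading term}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Expand $\langle\OO_f\OO_{f'_z}\rangle_\Lambda$ by Wick's theorem and let $\Lambda$ increase to $\G$. By the estimates of Section \ref{sec:moment}, each factor converges to its infinite-volume value. Sort the terms by the number $k$ of variables $d_e\phi$ of $\OO_f$ that are contracted with $\OO_{f'_z}$. Both operators have charge zero, so there are also $k$ contractions in the opposite direction.

Let $J'$ be the bilinear form of the zipper at $y$. Take $e,\tilde e$ near $x$, and $e',v$ near $y$. Summing \eqref{eq:dipole} along that zipper gives
\begin{align*}
g_e(v)&=g_e(y)+O(r^{-2}),\\
J'(g_e,g_{e'})&=g_e(y)\,J'(1,g_{e'})+O(r^{-2}\log r),\\
J'(g_e,g_{\tilde e})&=O(r^{-2}),
\end{align*}
where $g_e(y)=O(1/r)$. The same estimates hold with $x$ and $y$ exchanged. Every contraction between the two operators thus costs a factor $O(1/r)$.

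The terms with $k=0$ add up to $\nu(f)\nu(f')$, and those with $k\geq2$ are $O(r^{-4})$. In the terms with $k=1$, we may replace each of the two distant dipole potentials by a constant, with total error $O(r^{-3}\log r)$. By the definition of $q_e$, what remains is the cross contraction of $\sum q_e\,d_e\phi\,\psi_x$ with $\sum q'_{e'}\,d_{e'}\phi\,\psi_y$. By \eqref{eq:dipole} and \eqref{eq:mu}, it equals
\[
-\sum_eq_eg_e(y)\sum_{e'}q'_{e'}g_{e'}(x)=\kappa^2\,\frac{(\mu_f\cdot z)(\mu_{f'}\cdot z)}{|z|^4}+O(r^{-3}).
\]
Proposition \ref{prop:error} completes the proof.
\end{proof}

\section{Non-vanishing dipole moments}

\subsection{Vertices of degree three}

Let $Q=\{x\}$ be a hole with three nodes. Let $H$ be the graph with $x$ deleted, and let $P=\nu(h(x)=1)>0$. This is the limiting ratio of the numbers of spanning trees of $H$ and $\G$. Let $\tilde p$ be a harmonic map on $H$ with $\tilde p-p$ bounded. Run random walk on the dual graph from infinity until it hits one of the three faces at $x$. Let $m_i$ be the probability that it hits the face opposite to $e_i$.

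\begin{proposition}\label{prop:three}
The indicator of $\{h(x)=1\}$ has dipole moment zero. The indicator of $\{h(x)=2\}$ has dipole moment
\[
P\sum_{i=1}^3(1-3m_i)\,\tilde p(x_i).
\]
\end{proposition}

\begin{proof}
For height one, $w_f$ is the indicator of $|B|=3$. So $\OO_f=K_Q$, which contains only differences of $\psi$, and all $q_e$ vanish. For height two, $w_f$ is the indicator of $|B|\geq2$. We can take
\[
O=1+\frac12\sum_{i<j}(\phi_i-\phi_j)(\psi_i-\psi_j)-\frac3\epsilon(\phi_3-\phi_2)(\phi_1-\phi_2)+(\phi_3-\phi_2)\psi_1+(\phi_1-\phi_2)\psi_3,
\]
as one checks on the six patterns with two blocks.

We apply Wick's theorem on $H$. Let $\tilde g_{ij}$ be the potential of a unit current in $H$ from $x_i$ to $x_j$. Then
\begin{equation}\label{eq:two}
\nu(f)=P\Bigl(1+\frac12\sum_{i<j}\bigl(\tilde g_{ij}(x_i)-\tilde g_{ij}(x_j)\bigr)-3J(\tilde g_{12},\tilde g_{32})+\tilde g_{32}(x_1)+\tilde g_{12}(x_3)\Bigr),
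\end{equation}
and the same identity holds in finite volume.

The function $\tilde g_{ij}$ is a finite linear combination of the $g_e$. By Green's identity, it satisfies \eqref{eq:dipole} with $\tilde p_{ij}=\tilde p(x_i)-\tilde p(x_j)$ in place of $d_ep$. The proof of Theorem \ref{thm:main}(1) therefore applies on $H$. The factor $P$ has no correction of order $1/R$, by the first assertion. Differentiating \eqref{eq:two} with respect to added constants gives
\[
\mu_f=P\Bigl(\bigl(1-3J(\tilde g_{12},1)\bigr)\tilde p_{32}+\bigl(1+3J(\tilde g_{32},1)\bigr)\tilde p_{12}\Bigr).
\]

Now $J(\tilde g_{12},1)$ is the current crossing the zipper clockwise. The harmonic conjugate of $\tilde g_{12}$ is bounded, and we can normalize it to be $1$ on $F_1$ and $0$ on $F_2$ and $F_3$. Its value at infinity is then $m_3$. The zipper starts at $F_3$, so $J(\tilde g_{12},1)=m_3$. In the same way $J(\tilde g_{32},1)=-m_1$. The formula follows from $m_1+m_2+m_3=1$.
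\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Each of the first four lattices has a rotational symmetry about every vertex, so Corollary \ref{cor:rotation} and Theorem \ref{thm:main}(2) apply.

On $(3,12^2)$ we have $h(x)=3-2\cdot1_{\{h(x)=1\}}-1_{\{h(x)=2\}}$. It suffices to show that the vector in Proposition \ref{prop:three} is nonzero. The stopped dual walk can enter the triangle at $x$ only from the third dodecagon adjacent to that triangle. This dodecagon also shares an edge with each of the two dodecagons at $x$, and those can be entered from other faces as well. Hence the $m_i$ are not all equal.

It remains to show that the points $\tilde p(x_i)$ are affinely independent. Suppose that $\theta\cdot\tilde p$ takes the same value at all three. Then it extends harmonically to $x$, so it differs from $\theta\cdot p$ by a constant. Thus $\theta\cdot p$ is constant on the triangle at $x$. By symmetry, $p$ maps all triangles to congruent equilateral triangles. These are nondegenerate, since otherwise harmonicity would make $p$ constant. Therefore $\theta=0$.
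\end{proof}

\subsection{The square lattice}

\begin{proof}[Proof of Theorem \ref{thm:square}]
We first compute $\mu_f$. A vertex of height one burns after all its neighbours. So recurrent configurations with $h(0,0)=1$ correspond to recurrent configurations on the graph with the origin deleted, with the neighbouring heights lowered by one. In that graph $x=(1,0)$ has degree three, and our event is that it has height two.

The proof of Proposition \ref{prop:three} applies with $H=\Z^2\setminus\{(0,0),(1,0)\}$. The ratio of tree numbers is now the known probability \cite{MD1, MR}
\[
P=\nu\bigl(h(0,0)=1,\,h(1,0)=2\bigr)=\frac{(4-\pi)(8-\pi)(3\pi-4)(3\pi-8)}{32\pi^4}.
\]

The hole consists of six unit squares in two rows of three. Let $m$ be the harmonic measure from infinity of a corner square, and $m'$ that of a middle square. Let $\varphi$ be the first coordinate of $\tilde p$, and put $\sigma=\varphi(2,0)-\varphi(1,1)$. The faces opposite to the two vertical edges at $x$ are corner squares. By reflection symmetry,
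\begin{equation}\label{eq:musquare}
\mu_f=-2P(1-3m)\,\sigma\,(1,0).
\end{equation}

The potential kernel $a(v)=G(0,0)-G(0,v)$ has the values \cite{LL}
\[
a(1,0)=\frac14,\qquad a(1,1)=\frac1\pi,\qquad a(2,0)=1-\frac2\pi,\qquad a(2,1)=\frac2\pi-\frac14.
\]
The potential of harmonic measure is constant on the six squares, so
\[
m+\Bigl(\frac14+\frac1\pi\Bigr)m'=\Bigl(\frac12+\frac2\pi\Bigr)m+\frac{m'}4,\qquad4m+2m'=1.
\]
This gives $m=1/(8-\pi)$.

The harmonic conjugate of $\varphi$, normalized to vanish on the six squares, is the second coordinate plus $\sum_w\sigma_wa(\cdot-w)$. The coefficients $\sigma_w$ are odd under reflection in the horizontal axis. By the Cauchy--Riemann equations they equal $\sigma$ on the upper corner squares. Let $\sigma'$ be the coefficient of the upper middle square. With $b=\frac1\pi-\frac14$, the vanishing conditions read
\[
4b\sigma+b\sigma'=\frac12,\qquad2b\sigma+\frac{\sigma'}4=\frac12.
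\]
Hence $\sigma=2\pi(\pi-2)/((4-\pi)(3\pi-4))$. Substituting into \eqref{eq:musquare} gives the stated value.

Theorem \ref{thm:main} and \eqref{eq:disc} now give all assertions, except the bound $O(R^{-1})$ when $\Lambda^c$ is disconnected. The estimate $\langle\OO_f\rangle_\Lambda=\nu(f)+O(R^{-1})$ did not use connectedness. The value of $O$ on a grove is bounded, since a Jordan curve has winding numbers $0$ or $\pm1$. It equals $w_f(\pi)$ unless the root block is nonempty and a loop of a floating tree leaves the disc of radius $R/2$ about $x$.

To count these groves, fix a root node $x_k$ and a set $S$ containing one node of each floating tree. There are boundedly many choices. At most $\tau$ forests rooted at $S\cup\{s\}$ connect $x_k$ to $s$, because each extends to a spanning tree. Condition on the path from $x_k$ to $s$. By Wilson's algorithm, random walk from some node must reach distance $R/2$ and return to $S$ without meeting this path. The walk makes a bounded expected number of visits to the neighbourhood of $Q$ before meeting the path. The discrete Beurling estimate \cite[Section 6.8]{LL} bounds the probability of each of the two crossings by $CR^{-1/2}$. So there are $O(\tau/R)$ such groves.
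\end{proof}

\begin{corollary}\label{cor:variance}
For every local function $f$ on $\Z^2$,
\[
\mathrm{Var}_\nu\Bigl(\sum_{z\in[1,N]^2}f_z\Bigr)=\frac{|\mu_f|^2}{4\pi}\,N^2\log N+O(N^2).
\]
Moreover, $\nu$ is not a finitary factor of an i.i.d.\ process with finite expected coding volume.
\end{corollary}

\begin{proof}
The first statement follows by summing Theorem \ref{thm:main}(2), whose error term is summable. A finitary coding with coding radius $\varrho$ gives $|\Cov_\nu(f,f_z)|\leq C\,\PP(\varrho>|z|/4)$ for large $z$. For the function in Theorem \ref{thm:square} this forces $\PP(\varrho>r)\geq cr^{-2}$. Hence $\E\varrho^2=\infty$.
\end{proof}

\end{document}
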